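\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\DeclareMathOperator{\GF}{GF}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{Disproof of a Conjecture of Helleseth: The Cross-Correlation of Maximal Linear Recursive Sequences Need Not Take the Value $-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\section*{Abstract}
Helleseth conjectured that an integer-valued cross-correlation function of two maximal linear sequences of period $p^m-1$ must take the value $-1$, and Katz proved this when the function is three-valued. We show that the conjecture is false for every prime $p$. It fails for a set of degrees $m$ of natural density one, which contains all sufficiently large powers of $2$.

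\section{Introduction}

Let $p$ be a prime, $q=p^m$, and $\alpha$ a generator of $\GF(q)^*$. Write $\Tr\colon\GF(q)\to\GF(p)$ for the absolute trace and $\psi(x)=\zeta_p^{\Tr(x)}$, where $\zeta_p$ is a primitive complex $p$th root of unity.
Up to a cyclic shift, every $p$-ary maximal linear sequence of period $q-1$ equals $\{\Tr(\alpha^{di})\}_{i\in\Z}$ for some {\it decimation} $d$, that is, a positive integer with $\gcd(d,q-1)=1$.
Its cross-correlation with $\{\Tr(\alpha^i)\}_{i\in\Z}$ is
$$C_d(t)=\sum_{x\in\GF(q)^*}\psi(x^d-\alpha^{-t}x).$$
The values of $C_d$ all lie in $\Z$ if and only if $d\equiv1\pmod{p-1}$ \cite[Theorem 4.2]{Helleseth}, a condition that is vacuous for binary sequences.

The following is known as the Vanishing Conjecture, or the $-1$ Conjecture.
\begin{conjecture}[Helleseth \cite{Helleseth}, Conjecture 5.1]\label{Vanishing}
If $q>2$ and $d\equiv1\pmod{p-1}$, then $C_d(t)=-1$ for some $t$.
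\end{conjecture}
Katz established it for those $C_d$ that take exactly three values.
\begin{theorem}[Katz \cite{KatzNote}, Theorem 1.4, for $p=2$; \cite{Katz}, Theorem 1.9]\label{KatzsTheorem}
A three-valued $C_d$ has $-1$ among its values.
\end{theorem}
Together with a theorem of Feng \cite{Feng}, this showed that a binary $C_d$ is never three-valued when $m$ is a power of $2$.
Conjecture \ref{Vanishing} is also known for Niho decimations \cite{Charpin,HLR}, for $d=q-2$ in characteristics $2$ and $3$ \cite{LW,KatzLivne}, and by computation for $p=2$ and $m\leq25$ (see \cite{KatzLangevin}).
Aubry and Langevin \cite{AL} proved that it holds modulo $3$.
The general case is Open Problem 4 in the survey of Helleseth and Li \cite{HL}.

We show that the three-valued hypothesis cannot be removed from Theorem \ref{KatzsTheorem}: Conjecture \ref{Vanishing} is false.
For binary sequences, nearly every decimation in a suitable residue class is a counterexample.
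\begin{theorem}\label{Binary}
Let $p=2$, let $r\geq1536$ be a prime power, and let $m$ be a multiple of $r$ with $m\geq r2^r$.
Among the decimations $d$ modulo $2^m-1$ with $d\equiv-1\pmod{2^r-1}$, a proportion of at least $1-2^{-40}$ have $C_d(t)\neq-1$ for all $t$.
\end{theorem}
For instance, $r=2^{11}$ gives counterexamples of period $2^{2^n}-1$ for every $n\geq2059$.
In arbitrary characteristic we prove the following.
\begin{theorem}\label{Main}
For every prime $p$ there is an $r_0$ with the following property.
If $r\geq r_0$ and $m$ is a multiple of $r$ with $m\geq rp^r$, then some decimation $d\equiv1\pmod{p-1}$ satisfies
$$|C_d(t)+1|\geq q^{1/r}\quad\text{for all $t$.}$$
In particular, the set of $m$ for which Conjecture \ref{Vanishing} fails over $\GF(p^m)$ has natural density one, and contains all sufficiently large powers of each integer greater than $1$.
\end{theorem}
\begin{remark}
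The decimations are obtained by counting, so we do not exhibit an individual one, and we have not tried to make the fields small.
Our method says nothing about prime $m$.
Nor does it address Helleseth's other conjecture, that $C_d$ is not three-valued when $m$ is a power of $2$, which is known for $p\leq3$ \cite{KatzNote,KatzDiv}.
\end{remark}

The proofs expand $1+C_d(t)$ in Gauss sums and apply Stickelberger's theorem.
This is the standard way to find the least $p$-adic valuation of these numbers, and Aubry, Katz, and Langevin \cite[Section 4]{AKL} bounded that minimum using characters lifted from a subfield.
We need to bound the greatest valuation instead.
We prescribe $d$ on the subfield $\GF(p^r)$ so that one Frobenius orbit of lifted characters contributes terms of very small valuation, and we choose the rest of $d$ at random so that all other terms have much larger valuation.
The orbit contributes a multiple of a Gaussian period, and this period is neither zero nor divisible enough to be cancelled by the other terms.

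\section{Proof of Theorem \ref{Binary}}

Until the last paragraph of this section, $p$ is any prime.
We use the {\it Walsh transform}
$$W_d(a)=\sum_{x\in\GF(q)}\psi(x^d+ax).$$
Since $W_d(-\alpha^{-t})=1+C_d(t)$, our aim is to make $W_d$ nonzero throughout $\GF(q)^*$.

Let $s(i)$ be the sum of the base $p$ digits of an integer $i\geq0$.
For $i\in\Z/(q-1)\Z$, let $\wt(i)$ be the digit sum of its least nonnegative representative.
Multiplication by $p$ permutes the $m$ digits cyclically, and carrying never increases a digit sum, so
\begin{equation}\label{Weights}
\wt(pi)=\wt(i),\qquad \wt(i+j)\leq\wt(i)+\wt(j),\qquad \wt(ni)\leq s(n)\wt(i)
\end{equation}
for every integer $n\geq0$.

Fix an extension $v$ of the $p$-adic valuation to the algebraic numbers, with $v(p)=1$, and let $\omega$ be the corresponding Teichm\"uller character of $\GF(q)^*$.
The Gauss sums
$$G(i)=\sum_{x\in\GF(q)^*}\omega(x)^{-i}\psi(x)$$
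satisfy $G(0)=-1$ and $G(pi)=G(i)$, and Stickelberger's theorem \cite[Chapter 11]{BEW} states that
\begin{equation}\label{Stickelberger}
v(G(i))=\frac{\wt(i)}{p-1}.
\end{equation}
For $x\neq0$ we have $(q-1)\psi(x)=\sum_{i=0}^{q-2}G(i)\omega(x)^i$.
Applying this to $\psi(x^d)$ and $\psi(ax)$ and summing over $x$ gives the well-known formula (cf.~\cite[Section 4]{AKL})
\begin{equation}\label{Expansion}
(q-1)W_d(a)=q+\sum_{\substack{0<i,j<q-1\\ di+j\equiv0\ (\mathrm{mod}\ q-1)}}G(i)G(j)\omega(a)^j\qquad(a\neq0).
\end{equation}

Our first lemma concerns Gaussian periods.
Criteria for their nonvanishing are known \cite{Evans,DGV}, and we include a proof of the case that we need.
\begin{lemma}\label{Periods}
Let $M$ be an odd positive integer, and let $H$ be a subgroup of $(\Z/M\Z)^*$.
Suppose that $h^{\rho-1}\equiv1\pmod{\rho^e}$ whenever $h\in H$, $\rho$ is prime, and $\rho^e\mid M$.
If $\zeta^M=1$, then $\eta=\sum_{h\in H}\zeta^h$ is nonzero, and $v(\eta)\leq M$.
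\end{lemma}
\begin{proof}
Let $n=\prod\rho^e$ be the order of $\zeta$, and write $\zeta=\prod\xi_\rho$ with $\xi_\rho$ of order $\rho^e$.
For each $\rho\mid n$, choose a character $\chi_\rho$ of order $\rho^{e-1}$ of the cyclic group $(\Z/\rho^e\Z)^*$.
It is trivial on the image of $H$, since $\rho-1$ is coprime to its order.
If $e=1$, then $\sum_x\chi_\rho(x)\xi_\rho^x=-1$.
If $e>1$, then $\chi_\rho$ is primitive, so this sum has absolute value $\rho^{e/2}$.
By the Chinese Remainder Theorem, the character $\chi=\prod\chi_\rho$ therefore satisfies
$$\sum_{x\in(\Z/n\Z)^*}\chi(x)\sum_{h\in H}\zeta^{xh}=|H|\sum_{x\in(\Z/n\Z)^*}\chi(x)\zeta^x\neq0.$$
The inner sums on the left are Galois conjugates of $\eta$, so $\eta\neq0$.

The norm of $\eta$ from the $M$th cyclotomic field to $\Q$ is thus a nonzero integer of absolute value at most $|H|^{\varphi(M)}$.
It is a product of algebraic integers, at least $|H|$ of which equal $\eta$.
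Hence $|H|\,v(\eta)\leq\varphi(M)\log_p|H|\leq M|H|$.
\end{proof}

Next, let $S$ be the set of all $x\in\Z/(q-1)\Z$ that can be written as
$$x=i-j\quad\text{with}\quad\wt(i)+\wt(j)\leq m/256.$$
We show that few elements of $S$ have small additive order, uniformly in $m$.
The spacing argument is the one used to count rational numbers in Cantor sets; see \cite[Theorem 4.1]{Schleischitz}.
\begin{lemma}\label{Sparse}
Every nonzero element of $S$ has order greater than $p^{255}$.
For each integer $n\geq1$, at most $3\cdot2^{0.15n}$ elements of $S$ have order at most $p^n$.
\end{lemma}
\begin{proof}
Regard $\Z/(q-1)\Z$ as a subgroup of the circle $\R/\Z$ by $x\mapsto x/(q-1)$.
For each $x\in S$, fix a representation $x=i-j$ as above with $0\leq i,j<q-1$.
The base $p$ expansions of $i/(q-1)$ and $j/(q-1)$ repeat the $m$ digits of $i$ and $j$ periodically.
Fix $k\geq1$.
For $0\leq b<m$, let $u$ and $u'$ be the fractional parts of $p^bi/(q-1)$ and $p^bj/(q-1)$, truncated after $k$ digits, and let $\sigma(x,b)$ be the sum of these $2k$ digits.
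Then $p^bx$ is at distance less than $p^{-k}$ from $u-u'$ on the circle, and the average of $\sigma(x,b)$ over $b$ is at most $k/256$.

If $k=255$, then $\sigma(x,b)=0$ for some $b$, so $p^bx$ is at distance less than $p^{-255}$ from $0$.
As $p^bx$ and $x$ have the same order, the first assertion follows.

Now take $k=2n+1$.
Let $Z$ be the number of pairs $(u,u')$ of $k$-digit strings with total digit sum at most $k/128$.
For $0<z<1$ we have $Zz^{k/128}\leq(1-z)^{-2k}$, and $z=1/256$ gives
$$Z\leq2^{k/16}(256/255)^{2k}\leq2^{0.075k}.$$
Distinct points of order at most $p^n$ are at distance at least $p^{-2n}\geq2p^{-k}$ from each other, so at most one of them is at distance less than $p^{-k}$ from a given $u-u'$.
Thus, for each $b$, at most $Z$ elements $x\in S$ of order at most $p^n$ have $\sigma(x,b)\leq k/128$.
But each $x\in S$ satisfies this inequality for at least half of the values of $b$.
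So the number of elements in question is at most $2Z\leq3\cdot2^{0.15n}$.
\end{proof}

We now describe what will be prescribed on the subfield.
Let $N=p^r-1$, let $0<A,B<N$ be integers with $A=\gcd(B,N)$, and put $M=N/A$ and $w=s(A)+s(B)$.
We call $(A,B)$ a {\it seed of length $r$} if the following hold.
\begin{enumerate}[(a)]
\item\label{SeedOrder} We have $\gcd(M,2(p-1))=1$, and $p^{\rho-1}\equiv1\pmod{\rho^e}$ whenever $\rho$ is prime and $\rho^e\mid M$.
\item\label{SeedLight} We have $w(w+1)\leq r/256$.
\item\label{SeedUnique} If $0<g,h<N$ satisfy $Bg\equiv Ah\pmod N$ and $s(g)+s(h)\leq w$, then $(g,h)\equiv(p^kA,p^kB)\pmod N$ for some $k$.
\end{enumerate}
For the next two propositions, fix such a seed, suppose that $m=r\ell$, and put $R=(q-1)/N$.
Let $\mathcal D$ be the set of decimations $0<d<q-1$ with
$$d\equiv1\pmod{p-1}\qquad\text{and}\qquad Ad+B\equiv0\pmod N.$$
The second condition says that $d$ is congruent to the unit $-B/A$ modulo $M$.
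Since $M$ and $p-1$ are coprime divisors of $q-1$,
\begin{equation}\label{Size}
|\mathcal D|=\frac{\varphi(q-1)}{\varphi(M)\varphi(p-1)}>0.
\end{equation}
For every $d\in\mathcal D$, the pairs
\begin{equation}\label{Orbit}
(i,j)\equiv(p^kAR,\,p^kBR)\pmod{q-1}\qquad(k\geq0)
\end{equation}
occur in the sum \eqref{Expansion}.
They have $s(i)+s(j)=w\ell$, because for $0<g<N$ the digits of $gR$ are $\ell$ copies of the $r$ digits of $g$.
We call $d\in\mathcal D$ {\it good} if every other pair in \eqref{Expansion} has $s(i)+s(j)\geq(w+1)\ell$.

\begin{proposition}\label{Good}
At least $(1-2^{-40})|\mathcal D|$ elements of $\mathcal D$ are good.
\end{proposition}
\begin{proof}
For $d\in\mathcal D$, let $c_d$ be the integer $(Ad+B)/N=(d+B/A)/M$.
Suppose that $d$ is not good, and take a pair $(i,j)$ in \eqref{Expansion}, not of the form \eqref{Orbit}, with $s(i)+s(j)<(w+1)\ell$.
In $\Z/(q-1)\Z$, put
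$$x=Ni=p^ri-i,\qquad y=c_dx=(Ad+B)i=Bi-Aj.$$
Since $w\geq2$ and $w(w+1)\ell\leq m/256$, the rules \eqref{Weights} show that $x,y\in S$.

We claim that $x\neq0$.
Otherwise $R$ divides $i$, and hence also $j$, say $i=gR$ and $j=hR$ with $0<g,h<N$.
Then $dg+h\equiv0\pmod N$, so $Bg\equiv Ah\pmod N$.
Also $s(g)+s(h)=(s(i)+s(j))/\ell<w+1$.
By \eqref{SeedUnique}, the pair $(i,j)$ has the form \eqref{Orbit}, a contradiction.

It therefore suffices to count the $d\in\mathcal D$ for which there exist $x,y\in S$ with $x\neq0$, $Rx=0$, and $c_dx=y$.
Fix $x$ and $y$, and let $e$ be the order of $x$.
Then $e\mid R$, and $e>p^{255}$ by Lemma \ref{Sparse}.
The equation $c_dx=y$ forces the order of $y$ to divide $e$.
It also determines $c_d$ modulo $e$, and so determines $d$ modulo $Me$, which is a divisor of $q-1$.
By \eqref{Size}, the number of $d\in\mathcal D$ that satisfy it is at most
$$\frac{\varphi(q-1)}{\varphi(Me)}\leq\frac{\varphi(q-1)}{\varphi(M)\varphi(e)}\leq\frac{p\,|\mathcal D|}{\sqrt e},$$
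where we used $\varphi(e)\geq\sqrt e$ for $e>6$.
By Lemma \ref{Sparse}, there are at most $9\cdot2^{0.3n}$ relevant pairs $(x,y)$ with $p^{n-1}<e\leq p^n$.
Hence the proportion of elements of $\mathcal D$ that are not good is at most
$$\sum_{n\geq256}9\cdot2^{0.3n}p^{(3-n)/2}\leq9\cdot2^{3/2}\sum_{n\geq256}2^{-0.2n}<2^{-40}.$$
This proves the proposition.
\end{proof}

\begin{proposition}\label{Nonzero}
If $\ell\geq p^r$ and $d\in\mathcal D$ is good, then $W_d(a)$ is a nonzero integer multiple of $p^\ell$ for every $a\in\GF(q)^*$.
\end{proposition}
\begin{proof}
Let $H$ be the subgroup of $(\Z/M\Z)^*$ generated by $p$.
Since $A\mid B$, the distinct pairs \eqref{Orbit} correspond bijectively to the elements of $H$.
Put $\zeta=\omega(a)^{BR}$, so that $\zeta^M=1$, and let $\eta=\sum_{h\in H}\zeta^h$.
As $G(pi)=G(i)$, we can write \eqref{Expansion} as
$$(q-1)W_d(a)=G(AR)G(BR)\,\eta+E,$$
where $E$ is the sum of $q$ and the terms not indexed by \eqref{Orbit}.
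Since $d$ is good and $v(q)=r\ell\geq(w+1)\ell$, equation \eqref{Stickelberger} gives
$$v(G(AR)G(BR))=\frac{w\ell}{p-1},\qquad v(E)\geq\frac{(w+1)\ell}{p-1}.$$
By \eqref{SeedOrder}, Lemma \ref{Periods} applies and $(p-1)M$ divides $N$, so
$$0\leq(p-1)v(\eta)\leq(p-1)M\leq N<\ell.$$
The first summand thus has strictly smaller valuation than $E$, and
$$\frac{w\ell}{p-1}\leq v(W_d(a))<\frac{(w+1)\ell}{p-1}.$$
In particular $W_d(a)\neq0$.
It is an integer because $d\equiv1\pmod{p-1}$.
Finally, $w\equiv A+B\equiv Ad+B\equiv0\pmod{p-1}$, so $w\geq p-1$ and $p^\ell\mid W_d(a)$.
\end{proof}

To finish the proof of Theorem \ref{Binary}, let $p=2$ and let $r\geq1536$ be a power of a prime $\rho_0$.
We check that $(1,1)$ is a seed of length $r$; here $M=2^r-1$ and $w=2$.
Since $2^r\equiv2\pmod{\rho_0}$, no prime $\rho$ dividing $M$ divides $r$.
If $\rho^e\mid M$ with $e\geq1$, then the order of $2$ modulo $\rho^e$ divides both $r$ and $\rho^{e-1}(\rho-1)$, and so divides $\rho-1$.
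This gives \eqref{SeedOrder}.
Condition \eqref{SeedLight} reads $r\geq1536$.
In \eqref{SeedUnique} we must have $g=h$ and $s(g)=1$, as required.
For this seed, $\mathcal D$ consists of the decimations $d\equiv-1\pmod{2^r-1}$, so Theorem \ref{Binary} follows from Propositions \ref{Good} and \ref{Nonzero}.

\section{Proof of Theorem \ref{Main}}

It remains to find seeds in every characteristic and of every large length.
We take $A$ to be small, but divisible enough to remove from $N$ the factors that would violate \eqref{SeedOrder}.
We give $B$ many widely spaced digits in order to force \eqref{SeedUnique}.
The following observation will keep $\gcd(B,N)$ small.

\begin{lemma}\label{Gcd}
If $0<N'\leq p^r$, then among any $r$ consecutive positive integers there is one whose greatest common divisor with $N'$ is at most $pr$.
\end{lemma}
\begin{proof}
Call the integers $n_1<\cdots<n_r$.
Given a prime $\rho$, choose $k$ for which the $\rho$-adic valuation $v_\rho(n_k)$ is largest.
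For $j\neq k$ we have $v_\rho(n_j)\leq v_\rho(j-k)$, and $\prod_{j\neq k}|j-k|=(k-1)!\,(r-k)!$ divides $(r-1)!$.
Hence $\prod_j\gcd(n_j,N')$ divides $N'(r-1)!$, which is at most $(pr)^r$.
\end{proof}

\begin{proposition}\label{Seeds}
For each prime $p$, there is a seed of every sufficiently large length $r$.
\end{proposition}
\begin{proof}
Let $\lambda$ be the least integer with $p^\lambda>p^3r^2$, and put
$$K=2p\lambda,\qquad T=5K^2,\qquad L=8T,\qquad b_k=L(2Kk^2+k)\quad(0\leq k\leq K).$$
Since $K=O(\log r)$ for fixed $p$, we may assume that $r>480K^5$, so that $b_K<r/4$.
The number $(b_k-b_l)/L=(k-l)(2K(k+l)+1)$ is congruent to $k-l$ modulo $2K$.
So for $1\leq k,l\leq K$, a nonzero difference $b_k-b_l$ determines $k-l$, then $k+l$, and hence the pair $(k,l)$.

Let $D=\gcd(N,(p^2-1)r)$, and consider the integers
$$B=B_0+\sum_{k=1}^Kp^{b_k}\qquad\text{with $1\leq B_0\leq Dr$ and $D\mid B$.}$$
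The quotients $B/D$ are $r$ consecutive integers.
By Lemma \ref{Gcd} we can choose $B_0$ so that
$$A=\gcd(B,N)=D\gcd(B/D,N/D)\leq Dpr.$$
Then $A,B_0<p^\lambda$ and $B<N$, and
$$w=s(A)+s(B_0)+K\leq2(p-1)\lambda+K\leq2K-2.$$
In particular $w(w+1)\leq4K^2\leq r/256$, which is \eqref{SeedLight}.

To verify \eqref{SeedOrder}, let $\rho^e\mid M$ with $\rho$ prime and $e\geq1$.
As $M$ divides $N/D$,
\begin{equation}\label{Exponent}
e\leq v_\rho(N)-v_\rho(p^2-1)-v_\rho(r).
\end{equation}
We use the elementary identity $v_\rho(z^r-1)=v_\rho(z-1)+v_\rho(r)$, valid if $\rho$ is odd and $\rho\mid z-1$, or if $\rho=2$ and $4\mid z-1$.
If $\rho\mid p-1$, then $z=p^2$ gives $v_\rho(N)\leq v_\rho(p^2-1)+v_\rho(r)$, contrary to \eqref{Exponent}.
So $\rho\nmid p(p-1)$, and in particular $\rho$ is odd.
Now $z=p^{\rho-1}$ gives $v_\rho(N)\leq v_\rho(p^{\rho-1}-1)+v_\rho(r)$, and \eqref{Exponent} shows that $\rho^e\mid p^{\rho-1}-1$.

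Finally, let $g$ and $h$ satisfy the hypotheses of \eqref{SeedUnique}.
We regard digit positions as points of the cycle $\Z/r\Z$, and write $\supp g$ and $\supp h$ for the positions of the nonzero digits of $g$ and $h$.
Multiplying out expresses each of $Bg$ and $Ah$ as a sum of fewer than $4K^2$ powers of $p$.
Reduce such a sum modulo $N$ by repeatedly replacing $p$ copies of $p^n$ with one copy of $p^{n+1}$, reading exponents modulo $r$.
There are fewer than $4K^2$ replacements, so each term advances fewer than $4K^2$ positions.
The result has at least one and fewer than $r$ nonzero digits, so it is the expansion of the least nonnegative residue, and is the same for $Bg$ and $Ah$.
Since $A<p^\lambda$ and $4K^2+\lambda\leq T$, we obtain two facts.
\begin{enumerate}[(i)]
\item\label{Near} If $x\in\supp g$ and $1\leq k\leq K$, then $x+b_k$ is within distance $T$ of a point of $\supp h$.
\item\label{Behind} Every point of $\supp h$ has the form $y-\delta$, where $0\leq\delta\leq T$ and $y$ is the position of a nonzero digit of $Bg\bmod N$.
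\end{enumerate}

Let $x,x'\in\supp g$.
The points $x+b_1,\ldots,x+b_K$ are more than $2T$ apart, so \eqref{Near} assigns to them $K$ distinct points of $\supp h$, and likewise for $x'$.
As $|\supp h|\leq2K-2$, these two sets of $K$ points share at least two elements.
So there are pairs $(k,l)$ and $(k',l')$ with $k\neq k'$ such that both $b_k-b_l$ and $b_{k'}-b_{l'}$ are within $2T$ of $x'-x$ on the cycle.
These two integers are multiples of $L=8T$ of absolute value less than $r/4$, so they are equal.
A nonzero difference would determine its pair, so both are zero.
Thus any two points of $\supp g$ are within $2T$ of each other.

After multiplying $g$ and $h$ by the same power of $p$ modulo $N$, we may therefore assume that $\supp g\subseteq[T,5T]$.
Then the integer
$$Bg=B_0g+\sum_{k=1}^Kg\,p^{b_k}$$
is less than $N$, and its nonzero digits lie in the intervals $[b_k+T,b_k+6T)$ for $0\leq k\leq K$.
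By \eqref{Behind}, we have $h=\sum_{k=0}^Kh_kp^{b_k}$ with $0\leq h_k<p^{6T}$.
Each $Ah_k$ is less than $p^L$, so $Ah<N$, and hence $Ah=Bg$ as integers.
Comparing digits in base $p^L$ shows that $Ah_k=g$ for $1\leq k\leq K$.
So $f=g/A$ is an integer, $h=fB$, and $Ks(f)\leq s(h)<2K$.
Therefore $f$ is a power of $p$, which proves \eqref{SeedUnique}.
\end{proof}

We can now prove Theorem \ref{Main}.
Choose $r_0$ so that a seed of length $r$ exists for all $r\geq r_0$.
If $r\geq r_0$ and $m=r\ell$ with $\ell\geq p^r$, then Proposition \ref{Good} supplies a good decimation $d\equiv1\pmod{p-1}$, and Proposition \ref{Nonzero} gives $|C_d(t)+1|\geq p^\ell=q^{1/r}$ for all $t$.

Thus, for each $r\geq r_0$, Conjecture \ref{Vanishing} fails over $\GF(p^m)$ for all but finitely many multiples $m$ of $r$.
Taking $r$ to be a fixed power of an integer $b>1$ covers all sufficiently large powers of $b$.
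Taking $r$ to be each prime between $r_0$ and $X$ in turn shows that the set of $m$ for which the conjecture holds has upper density at most
$$\prod_{\substack{r_0\leq r\leq X\\ r\text{ prime}}}\left(1-\frac1r\right).$$
This tends to $0$ as $X\to\infty$, and Theorem \ref{Main} is proved.

\end{document}
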